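\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{paralist}
\usepackage{times}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Result}{Main Result}
\theoremstyle{definition}
\newtheorem{ex}[The]{Example}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\def\leq{\leqslant}\def\geq{\geqslant}

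\title[Cell problem and convergence of entropy solutions]{The cell problem for forced multidimensional conservation laws and convergence of the entropy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L65, 35B27, 35B40, 35B15}
\keywords{Scalar conservation law, cell problem, large time behavior, multidimensional Burgers equation, compensated integrability, initial layer}

\begin{document}

\begin{abstract}
We study the conservation law $\phi(x)\partial_tu+\operatorname{div}F(u)=f(x)$ on the torus of dimension $d\geq2$, with a nondegenerate polynomial flux $F$ and a source $f$ of mean zero and arbitrary size. We prove that the cell problem $\operatorname{div}F(w)=f$ has bounded entropy solutions of every mean, under a condition on $F$ which is also necessary. For every bounded source and a generic weight $\phi$, we then prove that all entropy solutions converge to stationary ones. This fails for $\phi\equiv1$, even for the multidimensional Burgers flux. As applications, we construct time-periodic solutions and describe the initial layer in homogenization.
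\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec1}

Let $\T^d=\R^d/\Z^d$ be the flat torus of dimension $d\geq2$. We write $|B|$ for the Lebesgue measure of a set $B$ and $\|\cdot\|_p$ for the norm of $L^p(\T^d)$. Let $F=(F_1,\dots,F_d):\R\to\R^d$ be a polynomial map of degree $N$, put $a=F'$, and let $f$ be a function on $\T^d$ with mean zero. We denote by $\cC$ the set of smooth positive functions on $\T^d$, with the $C^\infty$ topology.

For $\phi\in\cC$, consider the forced conservation law
\begin{equation}\label{CL}\tag{CL$_\phi$}
\phi(x)\,\partial_tu+\dv F(u)=f(x),\quad x\in\T^d,
\end{equation}
together with its stationary version, the \emph{cell problem}
\begin{equation}\label{CP}\tag{CP}
\dv F(w)=f(x),\quad x\in\T^d.
\end{equation}
The classical case is $\phi\equiv1$, and a general $\phi$ plays the role of a porosity. The model flux is that of the multidimensional Burgers equation,
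\begin{equation}\label{burgers}
F(u)=\Big(\frac{u^2}{2},\frac{u^3}{3},\dots,\frac{u^{d+1}}{d+1}\Big).
\end{equation}
Equations \eqref{CL} and \eqref{CP} govern the small scales of the homogenization problem
\begin{equation}\label{hom}
\phi\Big(\frac x\ep\Big)\partial_tu^\ep+\dv F(u^\ep)=\frac1\ep f\Big(\frac x\ep\Big)\quad\text{in }(0,\infty)\times\R^d.
\end{equation}

Two questions arise. Does \eqref{CP} have a bounded entropy solution with a given mean? Do the solutions of \eqref{CL} converge to solutions of \eqref{CP} as $t\to\infty$? In one space dimension, integration in $x$ leads to a Hamilton-Jacobi equation. The first question is then answered by Lions, Papanicolaou and Varadhan \cite{LPV}, and the second, for uniformly convex fluxes, by Fathi \cite{Fathi}; see \cite{ESerre, AmadoriSerre, BianchiniDalibard} for the side of conservation laws. In several dimensions, both questions are understood without forcing \cite{ChenFrid, DebusscheVovelle} and in the presence of viscosity \cite{Dalibard07}. Homogenization with a forcing which depends on a single coordinate, for which cell solutions are explicit, is treated in \cite{AFS}.

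The inviscid forced problem in several dimensions has, to our knowledge, remained open. The closest work is Dalibard's homogenization theorem \cite{Dalibard09} for general periodic fluxes $A(y,u)$. There the existence of cell solutions above and below the data is a hypothesis, and the data are required to solve the cell problem. In \cite[Section 1.2]{Dalibard09}, Dalibard points out that cell solutions are not known in general. She also records the conjecture that, for a strongly nonlinear flux, the solution adjusts itself to a cell solution when the data are not so prepared. There are two difficulties. On a torus, every stationary subsolution is already a solution, so barriers are no easier to find than solutions. Moreover, there is no variational formula and no Aubry-Mather theory from which to read off the large time behavior.

\medskip
We shall use one of the following assumptions on the flux.
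\begin{enumerate}[\rm(F1)]
\item The polynomials $a_1,\dots,a_d$ are linearly independent.
\item The polynomials $1,a_1,\dots,a_d$ are linearly independent.
\end{enumerate}
Assumption (F2) is the usual nondegeneracy condition of \cite{LPT}, and it holds for \eqref{burgers}. Assumption (F1) is weaker, since it allows one linear component. No convexity of $F$ and no smallness of $f$ will be needed. Our first result settles the solvability of the cell problem for polynomial fluxes.

\begin{Result}\label{MR1}
Assume \mbox{\rm(F1)} and let $p>d$. For every $f\in L^p(\T^d)$ with mean zero and every $m\in\R$, equation \eqref{CP} has a bounded entropy solution with mean $m$. Every such solution $w$ satisfies
\begin{equation}\label{mainbound}
\|w-m\|_\infty\leq\tfrac12|m|+C\,(1+\|f\|_p),
\end{equation}
where $C$ depends only on $F$ and $p$. If \mbox{\rm(F1)} fails, then there is a continuous $f$ with mean zero for which \eqref{CP} has no bounded distributional solution.
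\end{Result}

The proof rests on Serre's compensated integrability \cite{Serre18, Serre19}. This tool was applied to unforced conservation laws by Serre and Silvestre \cite{SerreSilvestre}, and De Giorgi's iteration was applied to them by Silvestre \cite{Silvestre}. The point here is that the periodic inequality has constant exactly one. The iteration can therefore start from a median of the solution, with no prior integral bound.

Our second result concerns the large time behavior.

\begin{Result}\label{MR2}
Assume \mbox{\rm(F2)} and let $f\in L^\infty(\T^d)$ have mean zero. Let $\cC_f$ be the set of those $\phi\in\cC$ for which every entropy solution of \eqref{CL} with bounded initial data converges in $L^1(\T^d)$, as $t\to\infty$, to a solution of \eqref{CP}. Then $\cC_f$ is a dense $G_\delta$ subset of $\cC$.

More precisely, for every $\phi\in\cC$ there is $g\in C^\infty(\T^d)$ such that $\phi+sg\in\cC_f$ for all but countably many of the real numbers $s$ with $\phi+sg\in\cC$.
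\end{Result}

Note that $F$ and $f$ are fixed, so the set of stationary solutions is not perturbed, and these need not be unique for a given mean. The genericity cannot be dropped: Example \ref{example} shows that $1\notin\cC_f$ for the flux \eqref{burgers} and a suitable smooth $f$. Multiplication by a positive function of $x$ changes the speed of the dynamics and preserves the stationary solutions; for Hamilton-Jacobi equations this is exploited in \cite[Section 5]{CCIZ}. We use it to detune the frequencies of the recurrent solutions. The main step is an orthogonality relation between recurrent solutions which belong to two different weights.

We give two applications.

\medskip
\noindent\emph{Application I:} For the one-dimensional Burgers equation with a time-periodic forcing, periodic solutions were constructed in \cite{JKM, E99}. We obtain them in every dimension.

\begin{Result}\label{MR3}
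Assume \mbox{\rm(F2)} and let $f\in L^p(\T^{1+d})$, $p>d+1$, have mean zero. For every $m\in\R$, the equation $\partial_tu+\dv F(u)=f(t,x)$ has a bounded entropy solution on $\T^{1+d}$ with mean $m$.
\end{Result}

\noindent\emph{Application II:} We return to \eqref{hom}, with data $u^\ep(0,x)=u_0(x,x/\ep)$ which need not be prepared. Write $[x]_\ep=\ep(\lfloor x_1/\ep\rfloor,\dots,\lfloor x_d/\ep\rfloor)$.

\begin{Result}\label{MR4}
Assume \mbox{\rm(F2)}, let $f\in L^\infty(\T^d)$ have mean zero, and let $u_0$ be bounded and continuous on $\R^d\times\T^d$. For every $\phi\in\cC$, the solutions $u^\ep$ are bounded uniformly in $\ep$ and $t$. If $\phi\in\cC_f$, then there is a continuous map $x\mapsto w(x,\cdot)\in L^1(\T^d)$, whose values solve \eqref{CP}, such that for every compact $K\subset\R^d$,
\[
\lim_{T\to\infty}\ \limsup_{\ep\to0}\int_K\Big|u^\ep(\ep T,x)-w\Big([x]_\ep,\frac x\ep\Big)\Big|\,dx=0.
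\]
\end{Result}

Thus, for \eqref{hom}, the conjectured adjustment to a cell solution in the initial layer takes place for every source and a generic weight, while Example \ref{example} shows that (F2) alone does not guarantee it. We do not treat general fluxes $A(y,u)$, and we do not know whether $1\in\cC_f$ for a generic $f$.

The paper proceeds as follows. Section \ref{sec2} recalls the facts we need on entropy solutions and compensated integrability. In Section \ref{sec3} we derive the uniform estimate and prove Main Result \ref{MR1}. Section \ref{sec4} contains the counterexample and the proof of Main Result \ref{MR2}. The applications are proved in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

Let $h\in L^1(\T^d)$. A function $u\in L^\infty(\T^d)$ is an \emph{entropy solution} of $\dv F(u)=h$ if
\begin{equation}\label{entropy}
\dv q_\eta(u)\leq\eta'(u)\,h
\end{equation}
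in the sense of distributions, for every convex $\eta\in C^2(\R)$, where $q_\eta'=\eta'a$. For \eqref{CL}, the term $\phi\,\partial_t\eta(u)$ is added on the left. By approximation, these inequalities also hold for $\eta(u)=|u-k|$, with $\sgn0=0$ and the entropy flux
\[
q(u,k)=\sgn(u-k)\,\big(F(u)-F(k)\big).
\]
The word \emph{solution} always means bounded entropy solution, the bound being local in time for Cauchy problems. We denote by $\cS$ the set of solutions of \eqref{CP}, and we put $\|u\|_\phi=\int_{\T^d}\phi|u|\,dx$.

The next facts are classical \cite{Kruzhkov, Crandall}. The weight is absorbed by taking $\phi u$ as the unknown, and a bounded source is reached by approximation in $L^1$.

\begin{Pro}\label{classical}
Let $f\in L^\infty(\T^d)$ have mean zero and let $\phi\in\cC$.
\begin{enumerate}[\rm(1)]
\item For $\lambda>0$ and $v\in L^\infty(\T^d)$, the equation
\begin{equation}\label{damped}
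\lambda(u-v)+\dv F(u)=f
\end{equation}
has a unique solution. It is nondecreasing in $v$ and has the same mean as $v$.
\item For $u_0\in L^\infty(\T^d)$, equation \eqref{CL} has a unique solution $t\mapsto U^\phi_tu_0$ in $C([0,\infty);L^1)$ with initial value $u_0$. The semigroup $U_t^\phi$ preserves the order and the mass $\int\phi u\,dx$, and it is nonexpansive for $\|\cdot\|_\phi$. Its set of common fixed points is $\cS$.
\item On $\R^d$, bounded data give a unique solution and the order is preserved. Solutions $u,\tilde u$ with values in $[-R,R]$ satisfy
\[
\int_{B(z,r)}\phi\,|u-\tilde u|(t)\,dx\leq\int_{B(z,r+Vt)}\phi\,|u-\tilde u|(0)\,dx,\qquad V=\frac{\max_{[-R,R]}|a|}{\min\phi}.
\]
\end{enumerate}
\end{Pro}

We use the following form of Panov's compactness theorem.

\begin{Pro}[\cite{Panov10}]\label{panov}
Let $\Omega\subset\R^n$ be open and let $\Phi:\Omega\times\R\to\R^n$ be smooth. Suppose that for all $z\in\Omega$ and $e\neq0$, the function $e\cdot\Phi(z,\cdot)$ is not constant on any nontrivial interval. Let $\{u_j\}$ be bounded in $L^\infty(\Omega)$, and suppose that for every $k\in\R$ the distributions
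\[
\dv\big[\sgn(u_j-k)\,(\Phi(z,u_j)-\Phi(z,k))\big]
\]
are locally bounded measures, uniformly in $j$. Then $\{u_j\}$ is precompact in $L^1_{\rm loc}(\Omega)$.
\end{Pro}

The bound on the measures holds for uniformly bounded entropy solutions whose sources are bounded in $L^1$, since the entropy dissipation has a sign. Hence Proposition \ref{panov} applies to $\dv F(u)=h$ under (F1). It applies to \eqref{CL} under (F2), with $\Phi=(\phi(x)u,F(u))$.

For a matrix field $A$, we write $(\Dv A)_i=\sum_j\partial_jA_{ij}$. The total variation of a measure is denoted by $\|\cdot\|_\cM$ and the operator norm of a matrix by $|\cdot|$. The next lemma is Serre's periodic inequality \cite{Serre18, Serre19}. We repeat his argument, because we need the exact form of the constants.

\begin{Lem}\label{serre}
Let $A$ be a bounded field of symmetric positive semidefinite matrices on $\T^d$ such that $\Dv A$ is a measure. For every constant symmetric positive definite matrix $Q$,
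\[
(\det Q)^{\frac1d}\Big(\int_{\T^d}(\det A)^{\frac1{d-1}}dx\Big)^{1-\frac1d}\leq\frac1d\int_{\T^d}\tr(QA)\,dx+|Q|^{\frac12}\,\big\|Q^{\frac12}\Dv A\big\|_\cM.
\]
\end{Lem}

\begin{proof}
After mollifying $A$ and adding a small multiple of the identity, we may suppose that $A$ is smooth and positive definite. Put $D=(\det A)^{1/(d-1)}$ and $D_0=\int D\,dx$. By the solvability of the periodic Monge-Amp\`ere equation \cite{Li}, there is $\psi\in C^\infty(\T^d)$ with
\[
Q+\nabla^2\psi>0,\qquad\det(Q+\nabla^2\psi)=\frac{D}{D_0}\det Q.
\]
The inequality of arithmetic and geometric means gives
\[
D\,\Big(\frac{\det Q}{D_0}\Big)^{\frac1d}=\det\big(A(Q+\nabla^2\psi)\big)^{\frac1d}\leq\frac1d\tr(QA)+\frac1d\tr(A\nabla^2\psi).
\]
The integral of the last term is $-\frac1d\int\nabla\psi\cdot\Dv A\,dx$. It remains to bound $P=Q^{-1/2}\nabla\psi(x)$. Since $\psi$ is periodic and $\psi(x)+\frac12x\cdot Qx$ is convex, we have $P\cdot\ell\leq\frac12|\ell|^2$, that is $|P|\leq|P-\ell|$, for all $\ell\in Q^{1/2}\Z^d$. Every point lies within distance $\frac12\sqrt d\,|Q|^{1/2}$ of this lattice. Hence $|P|\leq\frac12\sqrt d\,|Q|^{1/2}$, and the lemma follows.
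\end{proof}

Finally, we recall some facts on almost periodic functions \cite{LevitanZhikov}. A continuous map $X$ from $\R$ to a Banach space is almost periodic if its translates form a precompact set for the uniform norm. In that case, for every $\omega\in\R$ there is a coefficient $c_\omega$ such that
\begin{equation}\label{bohr}
\lim_{T\to\infty}\frac1T\int_0^Te^{-i\omega s}X(t+s)\,ds=e^{i\omega t}c_\omega\quad\text{uniformly in }t\in\R.
\end{equation}
The same limit is obtained with the weight $T^{-1}\zeta(s/T)$, where $\zeta\in C_c^\infty(\R)$ has integral one. If $c_\omega=0$ for all $\omega\neq0$, then $X$ is constant.

\section{Existence of stationary solutions and uniform estimates}\label{sec3}

In this section, $C$ and $c$ denote positive constants which depend only on $F$ and $p$. We begin with an inequality between two level sets of a solution.

\begin{Lem}\label{levels}
Assume \mbox{\rm(F1)}. Let $u$ be a solution of $\dv F(u)=h$ and put $\mu(k)=|\{u>k\}|$. If $M\geq1$ and $-M\leq k<l\leq M$, then
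\begin{equation}\label{levelineq}
\mu(l)^{1-\frac1d}\leq\mu(k)+C\,\frac{M^{N-1}}{(l-k)^N}\int_{\{u>k\}}|h|\,dx.
\end{equation}
\end{Lem}

\begin{proof}
Fix a nonnegative function $\vartheta_0\in C_c^\infty(0,1)$ which is not identically zero. Put $\delta=l-k$, $\vartheta(\xi)=\vartheta_0((\xi-k)/\delta)$ and
\[
B(r)=\int_{-\infty}^r\vartheta(\xi)\,a(\xi)\otimes a(\xi)\,d\xi.
\]
The matrix $B(l)$ is positive definite by (F1). We apply Lemma \ref{serre} with $A=B(u)$ and $Q=B(l)^{-1}$. Since $A=B(l)$ on $\{u>l\}$ and $0\leq A\leq B(l)\mathbf 1_{\{u>k\}}$, we get
\begin{equation}\label{level0}
\mu(l)^{1-\frac1d}\leq\mu(k)+|Q|^{\frac12}\,\big\|Q^{\frac12}\Dv A\big\|_\cM,
\end{equation}
provided that $\Dv A$ is a measure. We estimate the two factors of the last term. For a polynomial $P$ of degree at most $N-1$, write $\tilde P(s)=P(k+\delta s)$. The quantity $(\int\vartheta_0\tilde P^2ds)^{1/2}$ is a norm of $\tilde P$ in a space of dimension $N$, so it is equivalent to any other norm.

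First, let $e$ be a unit vector and $P=e\cdot a$. The points of $[-1,1]$ have the form $k+\delta s$ with $|s|\leq2M/\delta$, and $2M/\delta\geq1$. By (F1),
\[
c\leq\max_{[-1,1]}|P|\leq C\Big(\frac M\delta\Big)^{N-1}\Big(\int\vartheta_0\tilde P^2ds\Big)^{\frac12}=C\Big(\frac M\delta\Big)^{N-1}\Big(\frac{e\cdot B(l)e}{\delta}\Big)^{\frac12}.
\]
Therefore
\begin{equation}\label{level1}
|Q|^{\frac12}\leq C\,\delta^{-\frac12}(M/\delta)^{N-1}.
\end{equation}

Second, let $P$ be the $i$-th component of $Q^{1/2}a$ and put $\beta=\vartheta P$. The $i$-th row of $Q^{1/2}A$ is $\int_{-\infty}^u\beta a\,d\xi$. The definition of $Q$ gives $\int\vartheta P^2d\xi=1$, and so
\[
\int|\beta'|\,d\xi=\int|(\vartheta_0\tilde P)'|\,ds\leq C\delta^{-\frac12}.
\]
Write $\beta=\beta_+-\beta_-$ with $\beta_\pm(r)=\int_{-\infty}^r(\beta')^\pm d\xi$. These are nondecreasing $C^1$ functions, they vanish for $r\leq k$, and they are bounded by $C\delta^{-1/2}$. By \eqref{entropy} with $\eta'=\beta_\pm$,
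\[
\dv\int_{-\infty}^u\beta_\pm a\,d\xi=\beta_\pm(u)h-\nu_\pm
\]
with nonnegative measures $\nu_\pm$. Integration over $\T^d$ shows that the mass of $\nu_\pm$ is $\int\beta_\pm(u)h\,dx$. Thus $\Dv A$ is a measure, and
\begin{equation}\label{level2}
\big\|Q^{\frac12}\Dv A\big\|_\cM\leq C\delta^{-\frac12}\int_{\{u>k\}}|h|\,dx.
\end{equation}
Inserting \eqref{level1} and \eqref{level2} in \eqref{level0} gives \eqref{levelineq}.
\end{proof}

\begin{The}\label{apriori}
Assume \mbox{\rm(F1)} and let $p>d$. If $u$ is a solution of $\dv F(u)=h$ with mean $m$, then
\[
\|u-m\|_\infty\leq\tfrac12|m|+C(1+\|h\|_p).
\]
\end{The}

\begin{proof}
Let $k_0$ be a median of $u$, so that $|\{u>k_0\}|\leq\frac12$ and $|\{u<k_0\}|\leq\frac12$. For $M\geq\max\{1,2|k_0|\}$, put
\[
k_j=k_0+\frac M{16}(1-2^{-j})\in[-M,M],\qquad\mu_j=\mu(k_j).
\]
Lemma \ref{levels} and H\"older's inequality give
\[
\mu_{j+1}^{1-\frac1d}\leq\mu_j^{1-\frac1p}\,(1+\sigma2^{jN}),\qquad\sigma=C\|h\|_p/M.
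\]
Let $\gamma=(1-\frac1p)/(1-\frac1d)>1$. As long as the $\mu_j$ are positive, induction yields
\[
\gamma^{-j}\log\mu_j\leq-\log2+2\sum_{i=0}^\infty\gamma^{-i-1}\log(1+\sigma2^{iN}).
\]
The series tends to zero with $\sigma$. Hence, if $M\geq M_0:=C(1+\|h\|_p)$ with $C\geq1$ large enough, the right side is negative and $\mu_j\to0$. This means that $u\leq k_0+M/16$. The same argument applies to $-u$, which is a solution for the flux $-F(-\,\cdot)$ and the source $-h$. With $M=\max\{M_0,2|k_0|\}$, we conclude that
\[
\|u-k_0\|_\infty\leq M/16,\qquad\|u-m\|_\infty\leq M/8.
\]
If $M=M_0$, we are done. Otherwise $|k_0|\leq|m|+|k_0|/8$, and then $M/8=|k_0|/4\leq|m|/2$.
\end{proof}

We now construct solutions of \eqref{CP} by letting the damping in \eqref{damped} vanish, as is done in \cite{LPV} for Hamilton-Jacobi equations.

\begin{The}\label{existence}
Assume \mbox{\rm(F1)}, and let $f\in L^p(\T^d)$, $p>d$, have mean zero.
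\begin{enumerate}[\rm(1)]
\item For every $m\in\R$, there is $w\in\cS$ with mean $m$.
\item Suppose that $f$ is bounded, and let $w^-\leq w^+$ belong to $\cS$. For every $m$ between the means of $w^-$ and $w^+$, there is $w\in\cS$ with mean $m$ and $w^-\leq w\leq w^+$.
\end{enumerate}
\end{The}

\begin{proof}
(1) We may suppose that $p<\infty$. Take bounded functions $f_j$ with mean zero such that $f_j\to f$ in $L^p$. Let $u_j$ be the solution of \eqref{damped} with $\lambda=1/j$, $v=m$ and source $f_j$. It has mean $m$. Integrating \eqref{entropy} with $\eta(u)=|u-m|^p$, we find $\|u_j-m\|_p/j\leq\|f_j\|_p$. Thus $\dv F(u_j)=h_j$, where
\[
h_j=f_j-(u_j-m)/j,\qquad\|h_j\|_p\leq2\|f_j\|_p.
\]
By Theorem \ref{apriori}, $\{u_j\}$ is bounded in $L^\infty$, and hence $h_j\to f$ in $L^1$. By Proposition \ref{panov}, a subsequence of $\{u_j\}$ converges almost everywhere. The inequalities \eqref{entropy} pass to the limit, which is the required solution.

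(2) Let $v$ be a convex combination of $w^-$ and $w^+$ with mean $m$, and let $u_j$ solve \eqref{damped} with $\lambda=1/j$. Each $w^\pm$ solves \eqref{damped} with $w^\pm$ in place of $v$. Hence $w^-\leq u_j\leq w^+$, and we pass to the limit as before.
\end{proof}

\begin{proof}[Proof of Main Result \ref{MR1}]
Under (F1), apply Theorems \ref{existence} and \ref{apriori}. If (F1) fails, then $e\cdot F$ is constant for some unit vector $e$. If $w$ is a bounded distributional solution of \eqref{CP}, the nonconstant Fourier coefficients of $F(w)$ are then orthogonal to $e$, so that
\[
|\hat f(n)|\leq2\pi\,\dist(n,\R e)\,\|F(w)\|_1,\qquad n\in\Z^d\setminus\{0\}.
\]
By Dirichlet's approximation theorem, there are nonzero $n_j\in\Z^d$ with $|n_j|$ strictly increasing and $\dist(n_j,\R e)\leq4^{-j}$. The continuous function $f(x)=\sum_{j\geq1}2^{-j}\cos(2\pi n_j\cdot x)$ violates the above inequality for large $j$.
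\end{proof}

\section{Convergence of the entropy solutions}\label{sec4}

Throughout this section we assume (F2), and $f\in L^\infty(\T^d)$ is a fixed function with mean zero. We first show that convergence can fail. The example places one of the non-planar shocks described by Serre \cite{Serre21} inside a periodic solution.

\begin{ex}[A time-periodic solution]\label{example}
Let $F$ be given by \eqref{burgers} and let $\phi\equiv1$. Choose a smooth function $b\geq0$ on $\R/\Z$ which vanishes near $0$ and equals $1$ on $[\frac14,\frac34]$. Put
\[
f(x)=b(x_1)b'(x_1),\qquad\Gamma(t,x_2)=\tfrac12+\tfrac18\sin2\pi\big(x_2-\tfrac t3\big),
\]
and
\[
u(t,x)=\begin{cases}b(x_1)&\text{if }0\leq x_1<\Gamma(t,x_2),\\-b(x_1)&\text{if }\Gamma(t,x_2)<x_1<1.\end{cases}
\]
Off the surface $x_1=\Gamma$, this is a classical solution. On the surface it jumps from $1$ to $-1$. With $\kappa=\partial_{x_2}\Gamma$, the space-time normal is $(\kappa/3,1,-\kappa,0,\dots,0)$, and the normal component of $(\xi,F(\xi))$ is
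\[
\Psi(\xi)=\frac{\xi^2}2+\frac\kappa3(\xi-\xi^3)=\frac12-(1-\xi^2)\Big(\frac12-\frac{\kappa\xi}3\Big).
\]
Since $|\kappa|\leq\pi/4$, we have $\Psi\leq\Psi(1)=\Psi(-1)$ on $[-1,1]$. These are the Rankine-Hugoniot and Oleinik conditions. So $u$ is a nonstationary entropy solution of period $3$. By contraction, no solution with $\|u_0-u(0)\|_1<\frac12\|u(0)-u(\frac32)\|_1$ converges as $t\to\infty$. In particular, convergence fails for some smooth data.
\end{ex}

Let $\cA_\phi$ be the set of all $v\in L^\infty(\R\times\T^d)$ which are almost periodic as maps from $\R$ to $L^1(\T^d)$ and satisfy $v(t+s)=U_s^\phi v(t)$ for $t\in\R$, $s\geq0$. Its time-independent elements form the set $\cS$. Part (1) of the next proposition follows the argument of Dafermos and Slemrod \cite{DafermosSlemrod}.

\begin{Pro}\label{attractor}
Let $\phi\in\cC$.
\begin{enumerate}[\rm(1)]
\item For every $u_0\in L^\infty(\T^d)$, the functions $U_t^\phi u_0$ are bounded uniformly in $t$ and $\phi$, and there is $v\in\cA_\phi$ with $\|U_t^\phi u_0-v(t)\|_1\to0$ as $t\to\infty$. In particular, $\phi\in\cC_f$ if $\cA_\phi=\cS$.
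\item If $v,\tilde v\in\cA_\phi$, then $v\vee\tilde v=\max\{v,\tilde v\}$ and $v\wedge\tilde v=\min\{v,\tilde v\}$ belong to $\cA_\phi$.
\end{enumerate}
\end{Pro}

\begin{proof}
We drop the superscript $\phi$.

(1) By Main Result \ref{MR1} with $\pm m$ large, $u_0$ lies between two elements of $\cS$. So does $U_tu_0$, which proves the bound. If $t_j\to\infty$, then by Proposition \ref{panov} a subsequence of the functions $U_{t_j+t}u_0$ converges in $L^1((-1,0)\times\T^d)$. By contraction, $U_{t_j}u_0$ converges along the same subsequence. Thus the orbit is precompact in $L^1$, and its $\omega$-limit set $\Omega$ is compact with $U_t\Omega=\Omega$.

A nonexpansive map of a compact metric space onto itself is an isometry. So $U_t$ extends to a group of isometries of $\Omega$, and the orbits of this group are almost periodic. Choose $t_j\to\infty$ such that $U_{t_j}u_0\to z$ and $U_{-t_j}z\to v_0$, and put $v(t)=U_tv_0$. Then
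\[
\|U_{t_j}u_0-v(t_j)\|_\phi\leq\|U_{t_j}u_0-z\|_\phi+\|U_{-t_j}z-v_0\|_\phi\to0.
\]
Since $\|U_tu_0-v(t)\|_\phi$ is nonincreasing, it tends to zero.

(2) The function $\|v(t)-\tilde v(t)\|_\phi$ is nonincreasing and almost periodic, hence constant. So the mass of $v\vee\tilde v=\frac12(v+\tilde v+|v-\tilde v|)$ is constant. By comparison,
\[
U_s\big((v\vee\tilde v)(t)\big)\geq(v\vee\tilde v)(t+s).
\]
The two sides have the same mass, so they are equal. Almost periodicity is clear, and the minimum is treated in the same way.
\end{proof}

To compare different weights, we use Kruzhkov's doubling of variables \cite{Kruzhkov} and keep the two time variables apart.

\begin{Lem}\label{twotimes}
Let $u$ and $\tilde u$ be solutions of \eqref{CL} with weights $\phi$ and $\tilde\phi$, each on an open time interval. For $\psi\in C(\T^d)$ put
\[
E_\psi(t,\tau)=\int_{\T^d}\psi(x)\,|u(t,x)-\tilde u(\tau,x)|\,dx.
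\]
Then, in the sense of distributions,
\begin{equation}\label{kato}
\partial_tE_\phi+\partial_\tau E_{\tilde\phi}\leq0.
\end{equation}
Moreover, for fixed $u_0\in L^\infty(\T^d)$ and $t\geq0$, the map $\phi\mapsto U^\phi_tu_0$ is continuous from $\cC$ to $L^1$.
\end{Lem}

\begin{proof}
Write the entropy inequality for $u(t,x)$ with $k=\tilde u(\tau,y)$, and that for $\tilde u(\tau,y)$ with $k=u(t,x)$. Test both with $\zeta(t,\tau)\varrho(x-y)$, where $\zeta\geq0$ and $\varrho$ is a mollifier, integrate in all variables and add. The flux terms cancel because $q$ is symmetric. The source terms are bounded by a constant times $\iint|f(x)-f(y)|\varrho(x-y)\,dx\,dy$. Letting $\varrho$ tend to the Dirac mass gives \eqref{kato}.

Now let $u=U^\phi_tu_0$ and $\tilde u=U_t^{\tilde\phi}u_0$. Both are bounded by some $R$ which does not depend on the weights. Let $\varrho_\delta$ be a mollifier supported in $(0,\delta)$, and put $D(t)=\int\varrho_\delta(s)E_{\tilde\phi}(t+s,t)\,ds$. We rewrite \eqref{kato} as $(\partial_t+\partial_\tau)E_{\tilde\phi}\leq\partial_tE_{\tilde\phi-\phi}$, which gives $D'\leq2R\|\varrho_\delta'\|_{L^1}\|\tilde\phi-\phi\|_\infty$. By contraction, $\|u(t+s)-u(t)\|_\phi\leq\|u(s)-u_0\|_\phi$. Hence
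\[
\|u(t)-\tilde u(t)\|_{\tilde\phi}\leq2\,\|\tilde\phi/\phi\|_\infty\sup_{0\leq s\leq\delta}\|u(s)-u_0\|_\phi+2Rt\,\|\varrho_\delta'\|_{L^1}\|\tilde\phi-\phi\|_\infty.
\]
Let $\tilde\phi\to\phi$, and then $\delta\to0$.
\end{proof}

We now pass to subgraphs. Put $Y=\T^d\times\R$, with points $(x,\xi)$ and Lebesgue measure. For $w\in L^\infty(\T^d)$, let
\[
G_w=\{(x,\xi)\in Y:\xi<w(x)\},\qquad\chi_w=\mathbf 1_{G_w}.
\]
Then $\|\chi_w-\chi_{\tilde w}\|_{L^1(Y)}=\|\chi_w-\chi_{\tilde w}\|_{L^2(Y)}^2=\|w-\tilde w\|_1$. So if $v\in\cA_\phi$ and $|v|\leq R$, the map $t\mapsto\chi_{v(t)}$ is almost periodic in $L^2(Y_R)$, where $Y_R=\T^d\times(-R,R)$. We denote its coefficients in \eqref{bohr} by $c_\omega(v)$. For $\omega\neq0$ we extend $c_\omega(v)$ by zero to an element of $L^2(Y)$, which does not depend on $R$. If $v\notin\cS$, then $c_\omega(v)\neq0$ for some $\omega\neq0$.

\begin{Lem}[Orthogonality]\label{orth}
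Let $v\in\cA_\phi$, $\tilde v\in\cA_{\tilde\phi}$ and $\omega,\tilde\omega\neq0$. Put $c=c_\omega(v)$ and $\tilde c=c_{\tilde\omega}(\tilde v)$. Then
\begin{equation}\label{orthid}
\int_{G_w}(\omega\phi-\tilde\omega\tilde\phi)\,c\,\overline{\tilde c}\;dx\,d\xi=0\quad\text{for every }w\in\cS.
\end{equation}
\end{Lem}

\begin{proof}
We have $v\wedge w\in\cA_\phi$ and $c_\omega(v\wedge w)=c\,\chi_w$. So it suffices to prove \eqref{orthid} with $Y$ in place of $G_w$.

By Lemma \ref{twotimes} for $v$ and $\tilde v$, the distribution $\nu=-\partial_tE_\phi-\partial_\tau E_{\tilde\phi}$ is a nonnegative measure on $\R^2$. Take $\zeta\in C_c^\infty(\R)$, $\zeta\geq0$, with integral one, and put $\zeta_T=T^{-2}\zeta(t/T)\zeta(\tau/T)$. Since $E_\phi$ and $E_{\tilde\phi}$ are bounded, $\int\zeta_T\,d\nu=O(1/T)$. As $\nu\geq0$, also $\int e^{-i\omega t+i\tilde\omega\tau}\zeta_T\,d\nu=O(1/T)$. An integration by parts then gives
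\[
\lim_{T\to\infty}\iint e^{-i\omega t+i\tilde\omega\tau}\,\zeta_T\,\big(\omega E_\phi-\tilde\omega E_{\tilde\phi}\big)\,dt\,d\tau=0.
\]
For large $R$,
\[
E_\psi(t,\tau)=\int_{Y_R}\psi\,\big(\chi_{v(t)}+\chi_{\tilde v(\tau)}-2\chi_{v(t)}\chi_{\tilde v(\tau)}\big)\,dx\,d\xi.
\]
The first two terms contribute nothing to the limit, because $\omega$ and $\tilde\omega$ are nonzero. The last one contributes $-2\int_Y\psi\,c\,\overline{\tilde c}$. This proves the identity.
\end{proof}

Let $\cF$ be the $\sigma$-algebra on $Y$ generated by the null sets and the sets $G_w$, $w\in\cS$. It does not depend on $\phi$. By a \emph{band} we mean a set $G_{w^+}\setminus G_{w^-}$, where $w^\pm\in\cS$, $w^-\leq w^+$ and $w^-\neq w^+$. By Proposition \ref{attractor} (2), the family $\{G_w\}_{w\in\cS}$ is closed under finite intersections. By Main Result \ref{MR1}, $Y$ is an increasing union of bands. So Lebesgue measure is $\sigma$-finite on $\cF$, and every bounded function $h(x)$ has a conditional expectation $\E h$ with respect to $\cF$.

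The next lemma relates the coefficients $c_\omega(v)$ to $\cF$. The idea of extracting solutions from the level sets of an averaged subgraph comes from Panov's work on measure-valued solutions \cite{Panov96}.

\begin{Lem}\label{measurable}
Let $v\in\cA_\phi$, $\omega\neq0$ and $c=c_\omega(v)$. Then $|c|$ is $\cF$-measurable. If $c$ is not zero in $L^2(Y)$, then $c\neq0$ almost everywhere on some band.
\end{Lem}

\begin{proof}
Fix $R$ with $|v|\leq R$. Let $\cP_0$ be the set of maps from $\R$ to $L^1(Y_R)$ of the form
\[
P(t)=\frac1n\sum_{j=1}^n\chi_{v_j(t)},\qquad n\in\N,\quad v_j\in\cA_\phi,\quad|v_j|\leq R.
\]
We may always suppose that $v_1\geq\dots\geq v_n$. Indeed, $P$ is unchanged when $v_j$ is replaced by $\max_{\#J=j}\min_{i\in J}v_i$, which belongs to $\cA_\phi$ by Proposition \ref{attractor} (2). For ordered families and $\theta\in(0,1)$,
\begin{equation}\label{levelset}
\{P(t)>\theta\}=G_{v_j(t)}\cap Y_R,\qquad j=\lfloor n\theta\rfloor+1.
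\end{equation}
Two elements of $\cP_0$ can be written with the same $n$, and their maximum and minimum are then computed term by term. Hence the closure $\cP$ of $\cP_0$ for the norm $\sup_t\|P(t)\|_{L^1(Y_R)}$ is stable under maxima, minima and translations in time.

For $T\in\frac{2\pi}{|\omega|}\N$, the function $(1+\cos\omega s)/T$ is a probability density on $[0,T]$. Since $t\mapsto\chi_{v(t)}$ is uniformly continuous, the map
\[
t\mapsto\frac1T\int_0^T(1+\cos\omega s)\,\chi_{v(t+s)}\,ds
\]
belongs to $\cP$. By \eqref{bohr}, so does $t\mapsto c_0+\re(e^{i\omega t}c)$, where $c_0=c_0(v)$. Take the maximum and the minimum of $n$ translates of this map, equally spaced over a period, and let $n\to\infty$. We find that the time-independent functions
\[
P^\pm=c_0\pm|c|
\]
belong to $\cP$. In particular, $0\leq P^-\leq P^+\leq1$.

Let $P_n\in\cP_0$ converge to $P^+$, and let $\theta\in(0,1)$ satisfy $|\{P^+=\theta\}|=0$. Then $\{P_n(t)>\theta\}$ converges in measure to $\{P^+>\theta\}$, uniformly in $t$. The elements of $\cA_\phi$ given by \eqref{levelset} therefore converge in $L^1$, uniformly in $t$, to a time-independent function $w_\theta^+$. This function is fixed by the semigroup, so $w^+_\theta\in\cS$. The same holds for $P^-$. Thus, for all but countably many $\theta$, we have $w_\theta^-\leq w_\theta^+$ and
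\[
\{P^-\leq\theta<P^+\}=G_{w_\theta^+}\setminus G_{w_\theta^-}
\]
up to a null set. The same argument shows that $\{P^\pm>\theta\}=G_{w^\pm_\theta}\cap Y_R$. Extend $P^\pm$ by $1$ for $\xi\leq-R$ and by $0$ for $\xi\geq R$. They are then $\cF$-measurable, and so is $|c|=\frac12(P^+-P^-)$. Finally,
\[
\int_0^1|\{P^-\leq\theta<P^+\}|\,d\theta=2\int_Y|c|\,dx\,d\xi.
\]
If this is positive, then $\{P^-\leq\theta<P^+\}$ is a band for some $\theta$, and $c\neq0$ on it.
\end{proof}

We also need to know that, with a nonzero source, the set $\cS$ contains no monotone line segment.

\begin{Lem}\label{segment}
Let $w,\rho\in L^\infty(\T^d)$, with $\rho\geq0$ and $\rho\not\equiv0$. If $\dv F(w+\theta\rho)=f$ for all $\theta\in[0,1]$, then $f=0$.
\end{Lem}

\begin{proof}
By (F2), we can write $F=F(0)+\sum_jP_je_j$, where $e_1,\dots,e_d$ is a basis of $\R^d$ and the $P_j$ are monic polynomials of degrees $2\leq n_1<\dots<n_d$. Put $D_j=e_j\cdot\nabla$ and $z=w\mathbf 1_{\{\rho>0\}}$. Then
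\begin{equation}\label{poly}
\sum_{i=1}^dD_i\big[P_i(z+\theta\rho)-P_i(z)\big]=0.
\end{equation}
The left side is a polynomial in $\theta$, so all its coefficients vanish.

We prove by descending induction on $j$ that $\rho$ and $z$ are invariant under the translations along $e_j$. Suppose this is known for all larger indices. The terms with $i>j$ in \eqref{poly} are then zero. Let $n=n_j$. The coefficient of $\theta^n$ gives $D_j\rho^n=0$, so $\rho$ is invariant along $e_j$. The coefficient of $\theta^{n-1}$ gives
\[
nD_j(z\rho^{n-1})+D_{j-1}\rho^{n-1}=0,
\]
where the second term is present only if $j>1$ and $n_{j-1}=n-1$. Applying $D_j$, we obtain $D_j^2(z\rho^{n-1})=0$. By Fourier series, $D_j(z\rho^{n-1})=0$. Since $z=0$ where $\rho=0$, the function $z$ is invariant along $e_j$.

It follows that $\rho$ is a positive constant and that $w=z$ is constant. Hence $f=0$.
\end{proof}

We can now choose the direction in which the weight is perturbed.

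\begin{Lem}\label{direction}
Suppose that $f\neq0$, and let $\phi\in\cC$. There is $g\in C^\infty(\T^d)$ such that $\E g/\E\phi$ is not almost everywhere constant on any band.
\end{Lem}

\begin{proof}
Let $\{h_j\}_{j\geq1}$ be the real trigonometric basis, ordered by increasing frequency. Fix uniformly bounded versions $r_j$ of $\E h_j/\E\phi$. For independent random numbers $\alpha_j$, uniformly distributed in $[0,1]$, put
\[
g=\sum_j2^{-j}\alpha_jh_j,\qquad r=\sum_j2^{-j}\alpha_jr_j.
\]
Then $g$ is smooth and $r=\E g/\E\phi$. If $y,y'\in Y$ and $r_j(y)\neq r_j(y')$ for some $j$, then $r(y)\neq r(y')$ with probability one. By Fubini's theorem, we can fix the $\alpha_j$ so that, for almost every pair $(y,y')$, the equality $r(y)=r(y')$ implies $r_j(y)=r_j(y')$ for all $j$.

Suppose that $r$ is constant on a band $G_{w^+}\setminus G_{w^-}$. Then each $r_j$ equals a constant $\kappa_j$ almost everywhere on this band. Let $w\in\cS$ satisfy $w^-\leq w\leq w^+$. Integrating over $G_w\setminus G_{w^-}\in\cF$, we get
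\[
\int_{\T^d}h_j\,(w-w^-)\,dx=\kappa_j\int_{\T^d}\phi\,(w-w^-)\,dx\quad\text{for all }j.
\]
This holds in particular for $w=w^+$. Hence $w=w^-+\theta(w^+-w^-)$ for some $\theta\in[0,1]$. By Theorem \ref{existence} (2), every $\theta\in[0,1]$ occurs. This contradicts Lemma \ref{segment}.
\end{proof}

We come to the main step.

\begin{The}\label{lines}
Suppose that $f\neq0$. Let $\phi\in\cC$, let $g$ be given by Lemma \ref{direction}, and put $\phi_s=\phi+sg$. There are at most countably many $s$ such that $\phi_s\in\cC$ and $\cA_{\phi_s}\neq\cS$.
\end{The}

\begin{proof}
Suppose there are uncountably many. For each of them choose $v_s\in\cA_{\phi_s}$ and $\omega_s\neq0$ such that $c^s:=c_{\omega_s}(v_s)\neq0$. Since $L^2(Y)$ is separable, we can find among these parameters a value $s$ and a sequence $s_n\neq s$ with $c^{s_n}\to c^s$ in $L^2(Y)$. We abbreviate $c=c^s$, $c^n=c^{s_n}$, $\omega=\omega_s$ and $\omega_n=\omega_{s_n}$. Observe that
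\[
\omega_n\phi_{s_n}-\omega\phi_s=\omega_n(s_n-s)\,(g-\kappa_n\phi_s),\qquad\kappa_n=\frac{\omega-\omega_n}{\omega_n(s_n-s)}.
\]
Lemma \ref{orth} therefore gives
\begin{equation}\label{detune}
\int_{G_w}(g-\kappa_n\phi_s)\,c\,\overline{c^n}\;dx\,d\xi=0\quad\text{for all }w\in\cS.
\end{equation}
Choosing $w$ so large that $c$ vanishes outside $G_w$, we see that $\kappa_n$ converges to
\[
\kappa=\int_Yg\,|c|^2\,dx\,d\xi\Big/\int_Y\phi_s|c|^2\,dx\,d\xi.
\]
Now let $n\to\infty$ in \eqref{detune}. The finite signed measure $(g-\kappa\phi_s)|c|^2\,dx\,d\xi$ vanishes on $Y$ and on every $G_w$ with $w\in\cS$. By the $\pi$-$\lambda$ theorem it vanishes on $\cF$. Since $|c|$ is $\cF$-measurable by Lemma \ref{measurable}, this means that
\[
(\E g-\kappa\,\E\phi_s)\,|c|^2=0\quad\text{almost everywhere}.
\]
By the same lemma, $c\neq0$ almost everywhere on some band. On that band $(1-\kappa s)\E g=\kappa\,\E\phi$. As $\E\phi>0$, we must have $1-\kappa s\neq0$. So $\E g/\E\phi$ is constant on the band, contrary to the choice of $g$.
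\end{proof}

In the remaining case $f=0$, no perturbation is needed.

\begin{Pro}\label{unforced}
If $f=0$, then $\cA_\phi=\cS$ for every $\phi\in\cC$.
\end{Pro}

\begin{proof}
Let $v\in\cA_\phi$, $\omega\neq0$ and $c=c_\omega(v)$. Constants belong to $\cS$, so $v\wedge\xi$ is a solution for every $\xi\in\R$. Differentiating its equation in $\xi$ gives $\phi\,\partial_t\chi_v+a(\xi)\cdot\nabla\chi_v=0$. Hence, for almost every $\xi$,
\[
i\omega\phi\,c(\cdot,\xi)+a(\xi)\cdot\nabla c(\cdot,\xi)=0.
\]
By (F2) and the Remez inequality, $|\{\xi\in[-R,R]:|e\cdot a(\xi)|\leq\sigma\}|\leq C_R\,\sigma^{1/N}$ for all unit vectors $e$ and all $\sigma\in(0,1]$. The Borel-Cantelli lemma then shows that $a(\xi)$ is Diophantine for almost every $\xi$. For such $\xi$ there is a smooth $\psi$ with $a(\xi)\cdot\nabla\psi=\phi-\phi_0$, where $\phi_0=\int\phi\,dx$. The function $b=e^{i\omega\psi}c(\cdot,\xi)$ satisfies
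\[
\big(2\pi n\cdot a(\xi)+\omega\phi_0\big)\,\hat b(n)=0,\qquad n\in\Z^d.
\]
By (F2), the first factor vanishes for only countably many pairs $(n,\xi)$. Hence $c=0$, and $v$ does not depend on time.
\end{proof}

\begin{proof}[Proof of Main Result \ref{MR2}]
The statement on the lines $\phi+sg$ follows from Theorem \ref{lines}, Proposition \ref{unforced} and Proposition \ref{attractor} (1). In particular, $\cC_f$ is dense in $\cC$.

Let $\{u_j\}$ be a sequence of bounded functions which is dense in $L^1(\T^d)$. Let $O_{j,n}$ be the set of $\phi\in\cC$ such that $\|U_t^\phi u_j-w\|_\phi<1/n$ for some $t\geq0$ and some $w\in\cS$. It is open by Lemma \ref{twotimes}, and it contains $\cC_f$. Conversely, let $\phi$ belong to all the sets $O_{j,n}$, and let $u_0$ be bounded. By contraction, for every $\delta>0$ there is $w\in\cS$ with $\|U^\phi_tu_0-w\|_\phi<\delta$ for all large $t$. So $U_t^\phi u_0$ converges in $L^1$. Its limit is bounded and fixed by the semigroup, and hence belongs to $\cS$. Thus $\cC_f=\bigcap_{j,n}O_{j,n}$.
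\end{proof}

\section{Applications: Periodic solutions and the initial layer}\label{sec5}

\subsection{Application I}
Here time is regarded as one more space variable. This is why we allowed a linear component of the flux in (F1).

\begin{proof}[Proof of Main Result \ref{MR3}]
By (F2), the flux $\xi\mapsto(\xi,F(\xi))\in\R^{1+d}$ satisfies (F1). Its cell problem on $\T^{1+d}$ is the equation $\partial_tu+\dv F(u)=f(t,x)$, with the same entropy inequalities. The result follows from Main Result \ref{MR1} in dimension $d+1$.
\end{proof}

\subsection{Application II}
During a time of order $\ep$, each period cell in \eqref{hom} is influenced by a bounded number of its neighbors. This reduces the initial layer to the large time behavior of \eqref{CL}.

\begin{proof}[Proof of Main Result \ref{MR4}]
By Main Result \ref{MR1}, there are $w^\pm\in\cS$ with $w^-(y)\leq u_0(x,y)\leq w^+(y)$. The functions $w^\pm(x/\ep)$ are stationary solutions of \eqref{hom}. Comparison gives the uniform bound on $u^\ep$.

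Let $\phi\in\cC_f$, and define
\[
w(z,\cdot)=\lim_{T\to\infty}U_T^\phi u_0(z,\cdot)\in\cS.
\]
By contraction, the maps $z\mapsto U_T^\phi u_0(z,\cdot)\in L^1(\T^d)$ are equicontinuous on compact sets. So $w$ is continuous in $z$, and the convergence is locally uniform in $z$.

Fix $T$, and consider a cell $Q_z=z+\ep[0,1)^d$, $z\in\ep\Z^d$, which meets $K$. The function
\[
u^{\ep,z}(t,x)=\big(U^\phi_{t/\ep}u_0(z,\cdot)\big)(x/\ep)
\]
is a solution of \eqref{hom} and obeys the same bound as $u^\ep$. By Proposition \ref{classical} (3), rescaled, there is $C$ independent of $\ep$ and $z$ such that
\[
\int_{Q_z}|u^\ep-u^{\ep,z}|(\ep T,x)\,dx\leq C\int_{B(z,C\ep(1+T))}\Big|u_0\Big(x,\frac x\ep\Big)-u_0\Big(z,\frac x\ep\Big)\Big|\,dx.
\]
The right side is $o(\ep^d)$ as $\ep\to0$, uniformly in these cells. On the other hand,
\[
\int_{Q_z}\Big|u^{\ep,z}(\ep T,x)-w\Big(z,\frac x\ep\Big)\Big|\,dx=\ep^d\,\big\|U_T^\phi u_0(z,\cdot)-w(z,\cdot)\big\|_1.
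\]
We sum over the $O(\ep^{-d})$ cells which meet $K$, let $\ep\to0$, and then let $T\to\infty$. This completes the proof.
\end{proof}

\end{document}
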